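\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\ms}{\mathbb{S}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\allowdisplaybreaks

\keywords{constant Q-curvature, non-uniqueness, complete metric, Paneitz operator.}
\subjclass{Primary: 53C18, Secondary: 53C21, 58J50.}

\begin{document}
\title[Non-uniqueness for constant Q-curvature]{Non-uniqueness of constant Q-curvature metrics in positive conformal classes of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
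\begin{abstract}
A conformal class on a closed four-manifold with positive Yamabe constant and positive total Q-curvature contains a metric of constant Q-curvature. We show that this metric need not be unique: an open set of such classes carries at least three. The source of the examples is a complete Q-flat metric whose expansion at infinity has a sign that cannot occur on $\mr^4$ with $Q\geq0$. We also prove a sharp Lichnerowicz type theorem for Q-curvature on the conformal sphere, and show that it fails on our examples.
\end{abstract}
\maketitle

\section{Introduction}

On a surface $(M^2,g)$, the metric $e^{2u}g$ has Gaussian curvature $K$ exactly when
$$-\Delta u+K_g=Ke^{2u}.$$
If $M$ is closed, there is a solution with $K$ constant, and it is unique up to scaling and conformal diffeomorphisms. If $M$ is open, the theorems of Cohn-Vossen and Bonnet--Myers restrict the curvature of complete solutions. A basic problem of conformal geometry is to decide how much of this picture survives for Q-curvature.

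On a four-manifold put $J=R/6$ and $A=\frac12(\Ric-Jg)$. The Q-curvature and the Paneitz operator are
$$Q=-\Delta J+2J^2-2|A|^2,\qquad P\varphi=\Delta^2\varphi+\dv\big((4A-2Jg)\nabla\varphi\big).$$
The unit sphere has $Q=6$, and
\begin{equation}\label{law}
P_g\varphi+Q_g=Q_{e^{2\varphi}g}\,e^{4\varphi}.
\end{equation}
For complete metrics the analogy with surfaces goes a long way. Chang, Qing and Yang \cite{CQY} proved a Cohn-Vossen inequality on $\mr^4$. Li \cite{Li} found obstructions of Bonnet--Myers and Kazdan--Warner type for complete conformal metrics on $\mr^n$ with finite total Q-curvature. Jiang, Li and Wang \cite{JLW} obtained Bonnet--Myers theorems on general four-manifolds from lower bounds on $Q$ and $R$.

On a closed four-manifold, $k=\int_MQ\,\ud v$ and
$$E(\varphi)=\int_M\varphi P\varphi\,\ud v=\int_M\big((\Delta\varphi)^2+(2Jg-4A)(\nabla\varphi,\nabla\varphi)\big)\ud v$$
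depend only on the conformal class. The metric $e^{2\varphi}g$ has constant Q-curvature if and only if $\varphi$ is a critical point of
\begin{equation}\label{functional}
\F(\varphi)=\frac12E(\varphi)+\int_MQ_g\varphi\,\ud v_g-\frac k4\log\int_Me^{4\varphi}\ud v_g .
\end{equation}
We call a conformal class \emph{positive} if its Yamabe constant and $k$ are both positive. In such classes the existence half of uniformization holds.

\begin{theorem}
{\bf (Chang--Yang \cite{CY}, Gursky \cite{Gu})} In a positive conformal class, $\F$ attains its minimum. Hence the class contains a metric with $Q\equiv6$.
\end{theorem}

It is natural to ask for the uniqueness half. When $k\leq0$ and $P\geq0$ has only constants in its kernel, uniqueness follows from the convexity of $\F$. On the round sphere it holds modulo M\"obius transformations \cite{CY2,WX}. For other positive classes, the known results also point towards uniqueness.

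\begin{theorem}\label{thm:known}
{\bf (V\'etois \cite{Ve}, Gursky--Streets \cite{GS})} Consider a positive conformal class other than that of the round sphere.
\begin{enumerate}
\item If it contains an Einstein metric, then it contains only one metric with $Q\equiv6$.
\item It contains only one metric with $R>0$ and $4\sigma_2(A)=Q+\Delta J\equiv6$.
\end{enumerate}
\end{theorem}

Non-uniqueness is known for the fourth order Q-curvature in dimensions $n\geq5$ \cite{BPS}, and for critical metrics of some determinants in dimension four \cite{GM1}. We know of no earlier example for Q-curvature in a positive class of a four-manifold. Our main result shows that uniqueness fails there, and that the failure is stable.

\begin{theorem}\label{thm:main}
There are a closed simply connected four-manifold $M$ and a non-empty $C^4$-open set of metrics $g$ on $M$ with the following property. The class $[g]$ is positive, and it contains at least three distinct metrics with $Q\equiv6$ and $R>0$, which are not all isometric. For some of these $g$, the functional $\F$ has two minimizers whose difference is not constant.
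\end{theorem}

The proof rests on a property of complete metrics. Let $e^{2w}|\ud x|^2$ be a normal metric on $\mr^4$, which means that $w$ is, up to a constant, the logarithmic potential of $Qe^{4w}/8\pi^2$. If $Q$ has compact support, the mean of $w$ over a large sphere $|x|=r$ equals
$$-\alpha\log r+C+\frac{b}{r^2},\qquad \alpha=\frac1{8\pi^2}\int Qe^{4w}\ud x,\quad b=-\frac1{32\pi^2}\int|x|^2Qe^{4w}\ud x .$$
Completeness forces $\alpha\leq1$, and the obstructions in \cite{Li} come from bounds on $\alpha$. The condition $Q\geq0$ also restricts the next coefficient, since it forces $b\leq0$. This second restriction disappears when the interior is not conformally flat, even though both the conformal Laplacian and the Paneitz operator stay positive. Let $\Gamma\cong\mathbb Z_3$ act on $\mr^4=\mathbb C^2$ by scalar multiplication.

\begin{theorem}\label{thm:complete}
There is a complete simply connected four-manifold $(N,g)$, isometric outside a compact set to the exterior of a ball in $\mr^4/\Gamma$, with the following properties.
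\begin{enumerate}
\item For every $\varphi\in C_c^\infty(N)$,
$$E(\varphi)\geq\frac9{10}\max\big\{\|\Delta\varphi\|_2^2,\|\nabla^2\varphi\|_2^2\big\},\qquad \int_N(|\nabla\varphi|^2+J\varphi^2)\ud v\geq\frac12\|\nabla\varphi\|_2^2 .$$
\item There is a complete metric $e^{2w}g$ with $Q\equiv0$ such that, on the end,
$$w=-\alpha\log r+v,\qquad v=O(r^{-2}),\qquad 0<\alpha<\tfrac1{10},$$
and the mean of $v$ over $\{|x|=r\}$ equals $br^{-2}$ with $b>0$.
\end{enumerate}
\end{theorem}

We obtain $M$ by joining two copies of $N$ along a long neck. On an infinite neck, Pohozaev's identity allows a solution to slide freely. The sign $b>0$ makes each copy of $N$ attract the solution. This gives two local minima of $\F$ and a mountain pass between them.

\begin{remark}
The manifold $N$ is a Gibbons--Hawking orbifold into which an Eguchi--Hanson space is glued with the opposite orientation. Biquard \cite{Bi} found the obstruction to making such a gluing Einstein, and Brendle and Kapouleas \cite{BK} studied oppositely oriented gluings following a question of Page. Lemma \ref{lem:EH} is an explicit instance of their obstruction. What is new here is that it makes two contributions to $b$ of the same order and of opposite signs, and that the orbifold can be chosen so that the positive one wins. Lowering the energy by an asymptotic coefficient goes back to Schoen \cite{Sc} and, for exponential nonlinearities, to \cite{DJLW}. Long necks were used for non-uniqueness in the Yamabe problem by Pollack \cite{Po}.
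\end{remark}

The examples also mark a limit of comparison geometry for Q-curvature. For Ricci curvature, the Bonnet--Myers theorem comes with Lichnerowicz's eigenvalue estimate. The analogous estimate for Q-curvature turns out to depend on the conformal class. For a conformal metric on $\ms^n$, written as $e^{2u}|\ud x|^2$ in stereographic coordinates, let $P=e^{-nu}(-\Delta)^{n/2}$ and $Q=e^{-nu}(-\Delta)^{n/2}u$. Let $\lambda_1$ denote the first non-zero eigenvalue of $P$.

\begin{theorem}\label{thm:eigen}
\begin{enumerate}
\item Let $n\geq4$ be even. A conformal metric on $\ms^n$ with $Q\geq(n-1)!$ satisfies $\lambda_1\geq n!$, with equality only for the round metrics of radius one.
\item Each conformal class in Theorem \ref{thm:main} contains a metric with $R>0$, $Q\geq6$ and $\lambda_1<24$.
\end{enumerate}
\end{theorem}

The paper is arranged as follows. Section \ref{sec:glue} constructs $(N,g)$ and computes its curvature integrals. Section \ref{sec:neck} estimates $\F$ on the double of $N$. Theorems \ref{thm:complete} and \ref{thm:main} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:eigen} in Section \ref{sec:sharp}.

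\section{Curvature estimates on a glued manifold}\label{sec:glue}

Let $\sigma_1,\sigma_2,\sigma_3$ be left invariant one-forms with $g_{\ms^3}=\sum\sigma_i^2$, and let $g_0$ be the flat metric. All $O(\cdot)$ estimates may be differentiated, each derivative costing one power of the radial coordinate. Constants in this section are independent of the small parameter $\varepsilon$. We fix a smooth cut-off function $\chi$ with $\chi=1$ on $(-\infty,2]$ and $\chi=0$ on $[3,\infty)$.

Fix a unit vector $a\in\mr^3$ and consider the Gibbons--Hawking metric \cite{GH}
$$g_Z=V|\ud\xi|^2+V^{-1}\theta^2,\qquad V(\xi)=\frac1{|\xi|}+\frac1{2|\xi-a|},\qquad\ud\theta=*\ud V .$$
Here $\theta$ is a connection form of period $2\pi$ on a circle bundle over $\mr^3\setminus\{0,a\}$. Adding one point over $a$ and one point $p$ over $0$ gives a complete Ricci-flat orbifold $Z$, which is smooth except at $p$.

\begin{lemma}\label{lem:Z}
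The function $\psi=4|\xi|+2|\xi-a|$ satisfies $\Delta\psi=8$ on $Z$. Near $p$ there are coordinates in $\mr^4/\{\pm1\}$, with radius $\rho$, in which
$$g_Z=g_0+\kappa h_0+B,\qquad h_0=-2\rho^2(\ud\rho^2+\rho^2\sigma_3^2),\qquad\kappa=\tfrac18,$$
where $B=O(\rho^4)$, and $\psi=2+O(\rho^2)$. Near infinity there are coordinates in $\mr^4/\Gamma$, with radius $r$, in which $g_Z=g_0+O(r^{-4})$ and $\psi=r^2+O(r^{-2})$.
\end{lemma}
\begin{proof}
On functions of $\xi$ the Laplacian is $V^{-1}\Delta_{\mr^3}$, so $\Delta\psi=8$. The potential $m/(2|\xi|)$ gives the flat metric on $\mathbb C^2/\mathbb Z_m$, with
$$|\xi|=\frac{\rho^2}{2m},\qquad\theta=m\sigma_3,\qquad|\ud\xi|^2=\frac{\rho^2}{m^2}\big(\ud\rho^2+\rho^2\sigma_1^2+\rho^2\sigma_2^2\big).$$
Near $p$ use these coordinates with $m=2$. Then $V=4\rho^{-2}(1+\kappa\rho^2+O(\rho^4))$ and, in a suitable gauge, $\theta=2\sigma_3+O(|\xi|)\ud\xi$. Hence
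$$g_Z=(1+\kappa\rho^2)(\ud\rho^2+\rho^2\sigma_1^2+\rho^2\sigma_2^2)+(1-\kappa\rho^2)\rho^2\sigma_3^2+O(\rho^4).$$
Taking $\rho(1+\kappa\rho^2/2)$ as the new radius gives the stated form.

Near infinity use $m=3$ and $r^2=6|\xi-a/3|$. Since $a/3$ is the centre of mass, $V$ and $\theta$ differ from the flat data by $O(|\xi|^{-3})$ and $O(|\xi|^{-3})\ud\xi$, and $\psi=6|\xi-a/3|+O(|\xi|^{-1})$.
\end{proof}

Put $s=\rho^2$ and $\Phi=s^2-\varepsilon^4$. On $\{s>\varepsilon^2\}\subset\mr^4/\{\pm1\}$ consider the coframe
$$e^0=\tfrac12\sqrt{s/\Phi}\,\ud s,\quad e^1=\sqrt{\Phi/s}\,\sigma_1,\quad e^2=\sqrt s\,\sigma_2,\quad e^3=\sqrt s\,\sigma_3 .$$
The Eguchi--Hanson metric $g_\varepsilon=\sum(e^i)^2$ is Ricci-flat and extends smoothly to $T^*\ms^2$, with the zero section at $s=\varepsilon^2$ \cite{EH}. In this coframe define
$$h_\varepsilon=-s\,g_\varepsilon+q\,\diag(-1,1,1,-1),\qquad q=s-\frac{2\varepsilon^4}{s+\varepsilon^2}.$$
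For $\varepsilon=0$ these formulas give back $g_0$ and $h_0$.

\begin{lemma}\label{lem:EH}
The tensor $h_\varepsilon$ is smooth on $T^*\ms^2$, and the linearized Ricci curvature is
$$\Ric'_{g_\varepsilon}(h_\varepsilon)=4\varepsilon^4s^{-2}\diag(-1,-1,1,1).$$
\end{lemma}
\begin{proof}
By scaling, take $\varepsilon=1$. Let $\ell$ be the distance to the zero section. The function $q=(s-1)(s+2)/(s+1)$ is a smooth multiple of $\ell^2$. The forms $\ell e^i$ are smooth, being smooth multiples of the radial, angular and two tautological one-forms of $T^*\ms^2$. So $h_\varepsilon$ is smooth.

A metric $\ud\ell^2+\sum a_i^2\sigma_i^2$ has diagonal Ricci tensor. In the orthonormal frame, $\Ric_{00}=-\sum a_i^{-1}\partial_\ell^2a_i$ and
\begin{equation}\label{bianchi}
\Ric_{ii}=-\Delta\log a_i+\frac{2\big(a_i^4-(a_j^2-a_l^2)^2\big)}{(a_1a_2a_3)^2},\qquad\{i,j,l\}=\{1,2,3\}.
\end{equation}
We split $h_1$ into three parts.

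The part $q\diag(-1,1,0,0)$ is the variation of $\Phi$ in the direction $q\Phi=s^3-3s+2$. For arbitrary $\Phi(s)$ we have $\Delta f=\frac4s(\Phi f')'$ and
$$\Ric_{00}=\Ric_{11}=2(\Phi'-s\Phi'')/s^2,\qquad\Ric_{22}=\Ric_{33}=(4s-2\Phi')/s^2 .$$
So this part contributes $-6g_1+6s^{-2}\diag(-1,-1,1,1)$.

The conformal part $-sg_1$ contributes
$$\nabla^2s+\tfrac12(\Delta s)g_1=6g_1-2s^{-2}\diag(-1,-1,1,1).$$

The part $q\diag(0,0,1,-1)$ is odd under exchanging the indices $2$ and $3$, so it can only change $\Ric_{22}-\Ric_{33}$. By \eqref{bianchi} the change is
$$-\frac4s\Big[\big((s^2-1)q'\big)'-\frac{2(s^2+1)}{s^2-1}q\Big].$$
Both terms in the bracket equal $2s+4(s+1)^{-2}$, so this part contributes zero.
\end{proof}

We now glue. Put $\delta=\varepsilon^{1/4}$ and $D=(g_\varepsilon-g_0)+\kappa(h_\varepsilon-h_0)$. For $\rho\geq2\varepsilon$,
\begin{equation}\label{sizes}
g_\varepsilon-g_0=O(\varepsilon^4\rho^{-4}),\qquad h_\varepsilon-h_0=O(\varepsilon^4\rho^{-2}).
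\end{equation}
Let $N$ be obtained from $Z$ by replacing a neighbourhood of $p$ with a disc bundle in $T^*\ms^2$. Define
$$g=\begin{cases}
g_\varepsilon+\kappa h_\varepsilon+(1-\chi(\rho/\varepsilon))B&\text{for }\varepsilon\leq\rho\leq2\delta,\\
g_Z+\chi(\rho/\delta)D&\text{for }3\varepsilon\leq\rho\leq3\delta,\\
g_0+\chi(\varepsilon^3r)(g_Z-g_0)&\text{for }r\geq\varepsilon^{-3},
\end{cases}$$
and $g=g_Z$ elsewhere. The definitions agree on overlaps, and $g$ is flat for $r\geq3\varepsilon^{-3}$. The group $\pi_1(Z\setminus\{p\})$ is generated by the circle fibre, which contracts over $a$. Hence $N$ is simply connected.

\begin{lemma}\label{lem:curv}
As $\varepsilon\to0$, we have $\|J\|_2+\|\Ric\|_{8/3}^2=O(\varepsilon^3)$ and
$$\int_NJ\,\ud v=-\frac{\pi^2}{24}\varepsilon^4+o(\varepsilon^4),\qquad\int_N2|A|^2\ud v=\frac{\pi^2}8\varepsilon^4+o(\varepsilon^4).$$
\end{lemma}
\begin{proof}
We first show that
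\begin{equation}\label{ric}
\Ric_g=4\kappa\varepsilon^4\rho^{-4}\diag(-1,-1,1,1)+O(\varepsilon^4\rho^{-2})\qquad\text{for }\rho\leq2\delta .
\end{equation}
For $\rho\leq3\varepsilon$ this follows from Lemma \ref{lem:EH}, because all other terms are $O(\varepsilon^2)$. For $3\varepsilon\leq\rho\leq2\delta$ write
$$\Ric_g=\kappa\Ric'_{g_\varepsilon}(h_\varepsilon)+\Ric'_{g_\varepsilon}(B)+\mathcal N(g_\varepsilon,\kappa h_\varepsilon+B),$$
where $\mathcal N$ is at least quadratic in its second argument. At $\varepsilon=0$ the last two terms add up to zero, since $g_Z$ is Ricci-flat and $\Ric'_{g_0}(h_0)=0$. By \eqref{sizes}, each differs from its value at $\varepsilon=0$ by $O(\varepsilon^4\rho^{-2})$. This proves \eqref{ric}. Its main term is trace-free, so $J=O(\varepsilon^4\rho^{-2})$ for $\rho\leq2\delta$.

Elsewhere $\Ric$ is supported in two annuli, where
\begin{equation}\label{annuli}
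\Ric=O(\varepsilon^4\delta^{-6})\ \text{ for }2\delta\leq\rho\leq3\delta,\qquad\Ric=O(r^{-6})\ \text{ for }2\leq\varepsilon^3r\leq3 .
\end{equation}
The two norm bounds follow from \eqref{ric} and \eqref{annuli}. The volume element of $g_\varepsilon$, integrated over the orbits, is $\frac{\pi^2}2s\,\ud s$. Therefore
$$\int_N2|A|^2\ud v=\frac12\int_{\varepsilon^2}^\infty\frac{64\kappa^2\varepsilon^8}{s^4}\,\frac{\pi^2}2s\,\ud s+o(\varepsilon^4)=8\pi^2\kappa^2\varepsilon^4+o(\varepsilon^4).$$

The region $\rho\leq2\delta$ and the outer annulus contribute $O(\varepsilon^4\delta^2+\varepsilon^6)$ to $\int R\,\ud v$. On the inner annulus we linearize $R$ at the Ricci-flat metric $g_Z$ and use the divergence theorem. This gives
\begin{equation}\label{flux}
\int_NR\,\ud v=-\int_{\rho=2\delta}(\dv D-\ud\tr D)(\mathbf n)\,\ud S+o(\varepsilon^4),
\end{equation}
where the unit normal $\mathbf n$ points towards increasing $\rho$. Computing the flux with $g_0+\kappa h_0$ in place of $g_Z$ causes an error $O(\varepsilon^4\delta^2)$. In the orthonormal frame of $g_0+\kappa h_0$, and for $\rho$ comparable to $\delta$, we have $D=\varepsilon^4\diag(H_0,H_1,H_2,H_3)+O(\varepsilon^4)$ with
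$$H_0=-H_1=\rho^{-4}+2\kappa\rho^{-2},\qquad H_3=-H_2=2\kappa\rho^{-2}.$$
The remainder has flux $O(\varepsilon^4\delta^2)$. For this metric $a_1=a_2=\rho$, $a_3=\rho\sqrt{1-2\kappa\rho^2}$, and the area of an orbit times $\mathbf n$ is $\pi^2\rho^3\partial_\rho$. The trace-free tensor $\diag(H_i)$ thus has flux
\begin{align*}
&\pi^2\rho^3\Big(\partial_\rho H_0+\sum_{i=1}^3(H_0-H_i)\,\partial_\rho\log a_i\Big)\\
&\qquad=\pi^2\rho^3\Big(-\frac4{\rho^5}-\frac{4\kappa}{\rho^3}+\frac4{\rho^5}+\frac{8\kappa}{\rho^3}-\frac{2\kappa}{\rho^3}\Big)+O(\rho^2)=2\pi^2\kappa+O(\rho^2).
\end{align*}
So $\int R\,\ud v=-2\pi^2\kappa\varepsilon^4+o(\varepsilon^4)$. Now insert $\kappa=1/8$.
\end{proof}

\begin{lemma}\label{lem:sob}
For $\varphi\in C_c^\infty(N)$ we have
$$\|\varphi\|_4\leq C\|\nabla\varphi\|_2,\qquad\|\nabla\varphi\|_4\leq C\|\nabla^2\varphi\|_2 .$$
For small $\varepsilon$, property \emph{(1)} of Theorem \ref{thm:complete} holds.
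\end{lemma}
\begin{proof}
Fix a small $\rho_0>0$. The metric $g$ is uniformly equivalent to $g_Z$ outside $\{\rho<\rho_0\}$, and to $g_\varepsilon$ on $\{\rho\leq3\rho_0\}$. The Sobolev inequality holds on the fixed asymptotically conical manifold $Z\setminus\{\rho<\rho_0\}$, with no boundary condition. It also holds for $g_\varepsilon$, with a constant independent of $\varepsilon$ by scaling. Apply the former to $\varphi$ and the latter to $\chi(\rho/\rho_0)\varphi$. This gives the first inequality, and applying it to $|\nabla\varphi|$ gives the second.

By Lemma \ref{lem:curv}, $\|\Ric\|_2=O(\varepsilon^2)$. Hence
$$\int|\Ric||\nabla\varphi|^2\ud v\leq C\varepsilon^2\|\nabla^2\varphi\|_2^2,\qquad\int|J|\varphi^2\ud v\leq C\varepsilon^2\|\nabla\varphi\|_2^2 .$$
Together with Bochner's formula, this proves (1).
\end{proof}

\section{Integral estimates along a long neck}\label{sec:neck}

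In this section $(N,g)$ and $w$ are any data satisfying the conclusions of Theorem \ref{thm:complete}. Constants may depend on them, but not on the parameter $T$ below. After scaling, the flat end is $\{r\geq1/2\}$. Extend $r$ to a smooth positive function on $N$ which is less than $1$ off the end. Put
$$\beta=1-\alpha,\qquad\Sigma=\ms^3/\Gamma,\qquad\tilde g=r^{-2}g,\qquad\|\varphi\|^2=\int\big(|\nabla\varphi|^2+|\nabla^2\varphi|^2\big)_{\tilde g}\,\ud v_{\tilde g}.$$
Hardy's inequality $\int f^2r^{-2}\ud v_g\leq C\int|\nabla f|^2\ud v_g$ and property (1) give, for $\varphi\in C^\infty_c(N)$,
\begin{equation}\label{hardy}
E(\varphi)\geq c\|\varphi\|^2,\qquad\int\big(|\nabla\varphi|^2+J\varphi^2\big)_{\tilde g}\,\ud v_{\tilde g}\geq c\int\varphi^2\ud v_{\tilde g}.
\end{equation}

Let $M_T$ be the double of $\{r\leq e^T\}$. Let $t=\log r-T$ on the first copy and $t=T-\log r$ on the second. Then $M_T$ consists of two caps and a neck $\{|t|\leq T\}$, on which $\tilde g=\ud t^2+g_\Sigma$. We also put $M_\infty=\mr\times\Sigma$. The cylinder has $Q=0$ and Paneitz operator
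$$\tilde P=(\partial_t^2+\Delta_\Sigma)^2-4\partial_t^2 .$$

Fix a smooth even function $U(t)$ with $U=-\beta|t|$ for $|t|\geq1$, and put $g_\infty=e^{2U}\tilde g$. Let $g_T$ be the reflection invariant metric on $M_T$ given by
$$g_T=e^{-2\beta T}e^{2w}g\quad\text{for }t\leq-2,\qquad g_T=e^{2\chi(t+4)v}g_\infty\quad\text{for }-T\leq t\leq0 .$$
Write $Q_T$, $\ud v_T$ and $\F_T$ for the objects attached to $g_T$, including $T=\infty$. The measure $Q_T\ud v_T$ is supported in $\{|t|\leq2\}$ and differs from $Q_\infty\ud v_\infty$ by $O(e^{-2T})$. The integral of $\tilde Pu$ over $\{|t|\leq2\}$ is $|\Sigma|\,[\bar u'''-4\bar u']_{-2}^2$, where $\bar u$ is the mean over $\Sigma$. Since $\bar v$ is a multiple of $e^{-2t}$, it does not contribute. So for every $T$
\begin{equation}\label{k}
k=8\beta|\Sigma|=16\pi^2\beta/3 .
\end{equation}

For finite $T$ we work in $H^2(M_T)$. For $T=\infty$ we work in the space $\mathcal H$ of $\Gamma$-invariant functions in $H^2(\ms^4)$, identifying $M_\infty$ conformally with $\ms^4/\Gamma$ minus the poles. Smooth functions which are constant near both poles are dense in $\mathcal H$. Set
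$$V_\pm(\varphi)=\int_{\{\pm t>0\}}e^{4\varphi}\ud v_T .$$
We call $\varphi$ \emph{balanced} if $V_-(\varphi)=V_+(\varphi)$, and \emph{normalized} if its $\tilde g$-mean over $\{|t|\leq1\}$ is zero.

We use the following cutting procedure. Among any $K$ consecutive slabs $[t_0,t_0+1]\times\Sigma$ of the neck there is one, $S$, that carries at most $\|\varphi\|^2/K$ of $\|\varphi\|^2$. Let $c_S$ be the mean of $\varphi$ on $S$. Put $\hat\varphi=\varphi-\eta\,(\varphi-c_S)$, where $\eta$ is a fixed bump function supported in $S$ and equal to $1$ on its middle third. Then $\hat\varphi=c_S$ on that middle third, and by Poincar\'e's inequality
\begin{equation}\label{cut}
|E(\hat\varphi)-E(\varphi)|+\big|\|\hat\varphi\|^2-\|\varphi\|^2\big|\leq C\|\varphi\|^2/K .
\end{equation}

\begin{lemma}\label{lem:norm}
For large $T$ and for $T=\infty$, we have $c\|\varphi\|^2\leq E(\varphi)\leq C\|\varphi\|^2$. For large finite $T$, the class $[g_T]$ is positive.
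\end{lemma}
\begin{proof}
The upper bound is clear, and the lower bound for $T=\infty$ is Hardy's inequality on $\mr^4$. For finite $T$ cut once. Then $\hat\varphi-c_S$ is a sum of two functions with disjoint supports, each compactly supported in a copy of $N$. So \eqref{hardy} and \eqref{cut} with $K$ large give the lower bound.

Next choose $\eta_-^2+\eta_+^2=1$ with $|\nabla\eta_\pm|\leq C/T$, each $\eta_\pm$ vanishing near one cap. Applying \eqref{hardy} to $\eta_\pm\varphi$ shows that the conformal Laplacian of $\tilde g$ on $M_T$ is at least $c-C/T^2$. Finally, $k>0$ by \eqref{k}.
\end{proof}

We recall the inequality of Adams \cite{Ad} and Fontana \cite{Fo}. On a closed four-manifold, if $\varphi$ has mean zero,
\begin{equation}\label{adams}
\log\int e^{4\varphi}\ud v\leq\frac1{8\pi^2}\int(\Delta\varphi)^2\ud v+C .
\end{equation}
The same holds for all $\varphi$ with compact support in the unit ball $B_1\subset\mr^4$. The next lemma is an improvement of Aubin's type \cite{Au} which is uniform in the length of the neck.

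\begin{lemma}\label{lem:MT}
For large $T$ and for $T=\infty$, every normalized $\varphi$ satisfies
\begin{equation}\label{MT}
\log V_-(\varphi)+\log V_+(\varphi)\leq\frac1{2\pi^2}E(\varphi)+C .
\end{equation}
Moreover, $\F_T(\varphi)\geq\frac17E(\varphi)-C$ for balanced $\varphi$.
\end{lemma}
\begin{proof}
Let $T$ be finite. Cut $\varphi$ in four slabs $S_1,\dots,S_4$ lying over the intervals
$$[-T,-T+K],\quad[-K-1,-1],\quad[1,K+1],\quad[T-K,T],$$
with means $c_1,\dots,c_4$. The cuts divide $M_T$ into five pieces, and $E(\hat\varphi)=E_1+\dots+E_5$ accordingly. The normalization gives $|c_2|+|c_3|\leq C_K\|\varphi\|$. We estimate the first three pieces.

Let $\varphi_1$ be $\hat\varphi-c_1$ on the first piece, extended by zero. It is supported in $N_K=\{r\leq e^K\}$, which embeds isometrically in a fixed closed manifold. By \eqref{adams} and property (1),
$$\log\int_{N_K}e^{4\varphi_1}\ud v_g\leq\frac{10}9\cdot\frac{E_1}{8\pi^2}+C_K(1+\|\varphi\|).$$
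Let $\varphi_2$ be $\hat\varphi-c_2$ on the second piece, extended by constants to $M_\infty$. With $|x|=e^t$, it lifts to a function with compact support in $B_1$ and $\int(\Delta\varphi_2)^2\ud x=3E_2$. Since $|x|^{-4\alpha}\in L^{10}(B_1)$, H\"older's inequality and \eqref{adams} give
$$\log\int_{B_1}e^{4\varphi_2}|x|^{-4\alpha}\ud x\leq\frac{10}9\cdot\frac{3E_2}{8\pi^2}+C .$$
Let $\varphi_3$ be $\hat\varphi$ on the third piece, extended by constants to $M_{K+2}$. Give $M_{K+2}$ a conformal metric which is flat on $\{|t|\leq K+1\}$. Then \eqref{adams} yields
$$\log\int_{\{|t|\leq K+1\}}e^{4\varphi_3}\ud v_{\tilde g}\leq\frac{E_3}{8\pi^2}+C_K(1+\|\varphi\|).$$
In each of the three cases $E_i\geq0$.

On the left half of the neck, $\ud v_T$ is comparable to $|x|^{-4\alpha}\ud x$. On $N_K$ we have $\ud v_T\leq C_Ke^{-4\beta T}\ud v_g$. Since $\varphi_2=c_1-c_2$ for $|x|\leq e^{-T}$, it follows that
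$$V_-(\hat\varphi)\leq C_Ke^{4c_2}\Big(1+\int_{N_K}e^{4\varphi_1}\Big)\int_{B_1}e^{4\varphi_2}|x|^{-4\alpha}+C\int_{\{|t|\leq K+1\}}e^{4\varphi_3}.$$
On each $S_i$, Adams' inequality with a non-sharp constant gives
$$\int_{S_i}e^{4\varphi}\ud v_T\leq Ce^{C\|\varphi\|^2/K}\int_{S_i}e^{4\hat\varphi}\ud v_T .$$
Therefore
$$\log V_-(\varphi)\leq\frac{10}9\cdot\frac{E_1+3E_2+E_3}{8\pi^2}+\frac CK\|\varphi\|^2+C_K(1+\|\varphi\|).$$
Add the corresponding bound for $V_+$, and use \eqref{cut} and Lemma \ref{lem:norm}. Since $10/3<4$, a large fixed $K$ gives \eqref{MT}. For $T=\infty$ we may assume that $\varphi$ is constant near the poles, and the same proof applies without $S_1$, $S_4$ and the caps.

If $\varphi$ is also balanced, \eqref{MT} gives $\log\int e^{4\varphi}\ud v_T\leq E(\varphi)/4\pi^2+C$. By \eqref{k}, $\F_T(\varphi)\geq(\frac12-\frac13)E(\varphi)-C\|\varphi\|-C$. The last claim follows, because $\F_T$ is unchanged by adding constants.
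\end{proof}

\begin{lemma}\label{lem:model}
The functional $\F_\infty$ is invariant under the translations
$$\varphi^\tau(t,\cdot)=\varphi(t+\tau,\cdot)+U(t+\tau)-U(t),\qquad\tau\in\mr .$$
Its infimum $\mu$ over $\mathcal H$ is attained by a function $\varphi_*$. Near each pole, $\varphi_*$ differs from a constant by a function bounded, with its first two $\tilde g$-derivatives, by $Ce^{-2|t|}$.
\end{lemma}
\begin{proof}
Translations preserve $\int e^{4\varphi}\ud v_\infty$. If $\varphi$ is smooth and constant near the poles and $u=\varphi^\tau+U$, then
$$\frac{\ud}{\ud\tau}\F_\infty(\varphi^\tau)=\int u_t\,\tilde Pu\,\ud v_{\tilde g}=-2|\Sigma|\,\big[u_t^2\big]_{-\infty}^{\infty}=0 .$$
This is Pohozaev's identity. Invariance on $\mathcal H$ follows by density.

The measure $\ud v_\infty$ has a density in $L^{10}(\ms^4)$, so $V_\pm$ are weakly continuous on $\mathcal H$. By Lemma \ref{lem:MT}, $\F_\infty$ has a minimizer $\varphi_*$ among balanced functions. Every function has a balanced translate, so $\varphi_*$ is a global minimizer. Near the pole $x=0$ it solves $\Delta^2\varphi_*=c|x|^{-4\alpha}e^{4\varphi_*}\in L^5$, and hence it is $C^3$. Its gradient at $0$ vanishes by $\Gamma$-invariance. The other pole is treated in the same way.
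\end{proof}

\begin{lemma}\label{lem:lower}
We have $\displaystyle\liminf_{T\to\infty}\ \inf\{\F_T(\varphi):\varphi\text{ balanced}\}\geq\mu$.
\end{lemma}
\begin{proof}
Let $\varphi_T$ be balanced and normalized, with $\F_T(\varphi_T)\leq C$ along a sequence $T\to\infty$. By Lemma \ref{lem:MT}, $\|\varphi_T\|\leq C$. Jensen's inequality on $\{0\leq\pm t\leq1\}$ bounds $V_\pm(2\varphi_T)$ from below, so \eqref{MT} gives $\int e^{8\varphi_T}\ud v_T\leq C$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{tail}
\int_{\{|t|\geq L\}}e^{4\varphi_T}\ud v_T\leq Ce^{-2\beta L}\qquad\text{for }L\leq T .
\end{equation}
Cut $\varphi_T$ once in each component of $\{T/2\leq|t|\leq T\}$. Discard the two outer pieces, whose energies are non-negative, and extend the middle piece by constants. We obtain $\varphi_T'\in\mathcal H$, equal to $\varphi_T$ on $\{|t|\leq T/2\}$, with $E(\varphi'_T)\leq E(\varphi_T)+C/T$.

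A subsequence converges weakly to some $\varphi\in\mathcal H$, and $e^{4\varphi_T}\to e^{4\varphi}$ in $L^1_{loc}(M_\infty)$. The linear term of $\F_T$ converges, and so does the logarithmic term by \eqref{tail}. Hence $\liminf\F_T(\varphi_T)\geq\F_\infty(\varphi)\geq\mu$.
\end{proof}

The sign of $b$ is used only in the next lemma.

\begin{lemma}\label{lem:upper}
We have $\displaystyle\limsup_{T\to\infty}\ \inf\F_T<\mu$.
\end{lemma}
\begin{proof}
Add a constant to $\varphi_*$ so that $\ud m=e^{4\varphi_*}\ud v_\infty$ is a probability measure, and regard $m$ as a measure on $\mr^4/\Gamma$ by $|x|=e^t$. Fix a large $\lambda$. The group $\mathrm U(2)$ acts transitively on $\Sigma$ and preserves $\F_\infty$. Averaging over this group shows that, after rotating $\varphi_*$,
$$\int_{\{\lambda|x|\geq e\}}v(\lambda x)\,\ud m\geq b\lambda^{-2}\int_{\{\lambda|x|\geq e\}}|x|^{-2}\ud m\geq c_0\lambda^{-2},$$
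where $c_0>0$ is independent of $\lambda$.

Take $\tau=T-\log\lambda$, so that $t+\tau=\log(r/\lambda)$ on the left half of the neck. On the slabs $\{T-1\leq|t|\leq T\}$, interpolate between $\varphi_*^\tau$ and its values at the poles. Extend the result by constants over the caps, and call it $\varphi_T$. By Lemma \ref{lem:model},
$$E(\varphi_T)\leq E(\varphi^\tau_*)+C\lambda^{-4}+o(1)\qquad\text{as }T\to\infty .$$
Since $\varphi_T=\varphi_*^\tau=O(T)$ on $\{|t|\leq2\}$, the linear terms of $\F_T(\varphi_T)$ and $\F_\infty(\varphi_*^\tau)$ differ by $O(Te^{-2T})$. Finally, Fatou's lemma and $e^{4v}\geq1+4v$ give
$$\liminf_{T\to\infty}\int e^{4\varphi_T}\ud v_T\geq\int_{\{\lambda|x|\geq e\}}e^{4v(\lambda x)}\ud m\geq1-C\lambda^{-4\beta}+4c_0\lambda^{-2}.$$
As $\F_\infty(\varphi_*^\tau)=\mu$, we conclude that
$$\limsup_{T\to\infty}\F_T(\varphi_T)\leq\mu-kc_0\lambda^{-2}+C\lambda^{-4\beta}.$$
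Since $4\beta>2$, this is less than $\mu$ for large $\lambda$.
\end{proof}

\section{Proofs}\label{sec:proofs}

{\bf Proof of Theorem \ref{thm:complete}:} Take $(N,g)$ from Section \ref{sec:glue} with $\varepsilon$ small. Property (1) is contained in Lemma \ref{lem:sob}. Let $\omega=|\ms^3/\Gamma|=2\pi^2/3$ and define $\alpha$ by
$$4\omega\alpha=-\int_NQ\,\ud v=\int_N(2|A|^2-2J^2)\ud v=\frac{\pi^2}8\varepsilon^4+o(\varepsilon^4).$$
Then $0<\alpha<1/10$ for small $\varepsilon$.

We first construct $w$. Fix a large $r_0$ independent of $\varepsilon$, and put $w_0=-\alpha(1-\chi(r/r_0))\log r$, extended by zero. The divergence theorem gives $\int Pw_0\,\ud v=4\omega\alpha$. Thus
$$f=-Q-Pw_0=\Delta J+\big(2|A|^2-2J^2-Pw_0\big)$$
has compact support and integral zero. The term in parentheses has $L^{4/3}$ norm $O(\varepsilon^3)$ off $\{r\geq r_0\}$ by Lemma \ref{lem:curv}. On $\{r\geq r_0\}$ it is $O(\varepsilon^4r^{-8})$.

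Let $\varphi\in C_c^\infty(N)$ have mean $c$ over $\{r_0\leq r\leq3r_0\}$. The Sobolev inequality for $\chi(r/r_0)(\varphi-c)$ and Poincar\'e's inequality on dyadic annuli give
$$\|\varphi-c\|_{L^4(N\setminus\{r>L\})}\leq CL\log L\,\|\nabla\varphi\|_4\qquad\text{for }L\geq2r_0 .$$
With Lemmas \ref{lem:curv} and \ref{lem:sob}, this yields
$$\Big|\int f\varphi\,\ud v\Big|=\Big|\int f(\varphi-c)\,\ud v\Big|\leq C\varepsilon^3E(\varphi)^{1/2}.$$
By the Riesz representation theorem and elliptic regularity, $Pv=f$ has a smooth solution with
\begin{equation}\label{v}
\|\nabla^2v\|_2+\|\nabla v\|_4=O(\varepsilon^3).
\end{equation}
Put $w=w_0+v$. By \eqref{law}, $e^{2w}g$ is Q-flat.

On the flat end $v$ is biharmonic. Its component in the spherical harmonics of degree $l\geq1$ is a combination of $r^{l+2},r^l,r^{-l},r^{-l-2}$, and its mean is a combination of $r^2,\log r,1,r^{-2}$. The bound \eqref{v} excludes the unbounded terms, and $\Gamma$-invariance excludes $l=1$. After subtracting a constant, $v=O(r^{-2})$ and its mean is $br^{-2}$ for some $b$. As $\alpha<1$, the metric $e^{2w}g$ is complete.

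It remains to show that $b>0$. Define $\Psi$ on $N$ by
$$\Psi=2+(1-\chi(\rho/\varepsilon))(\psi-2)\ \text{ for }\rho\leq3\varepsilon,\qquad\Psi=r^2+\chi(\varepsilon^3r)(\psi-r^2)\ \text{ for }r\geq\varepsilon^{-3},$$
and $\Psi=\psi$ elsewhere. By Lemma \ref{lem:Z} and \eqref{sizes}, the function $\Delta\Psi-8$ is $O(\varepsilon^4\rho^{-4})$ for $\rho\leq3\delta$ and $O(r^{-4})$ on the outer annulus in \eqref{annuli}, and it vanishes elsewhere. Hence $\|\Delta\Psi-8\|_2=O(\varepsilon^2)$. On a large sphere $\Psi=r^2$, and Green's formula gives
$$\int_N(\Psi Pw-wP\Psi)\ud v=\int_{r=L}\big(r^2\partial_r\Delta w-2r\Delta w+8\partial_rw\big)\ud S=-16\omega b .$$
Only the mean of $w$ enters the boundary integral, and its term $-\alpha\log r$ contributes zero. Since $Pw=-Q$,
\begin{equation}\label{b}
16\omega b=\int_NQ\Psi\,\ud v+\int_NwP\Psi\,\ud v .
\end{equation}
The last integral equals
$$\int_N\big(\Delta w\,(\Delta\Psi-8)+(2Jg-4A)(\nabla w,\nabla\Psi)\big)\ud v=O(\varepsilon^5).$$
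Indeed, on $\{\rho\leq3\delta\}$ we have $w=v$, and we use \eqref{v} together with $\|\Delta\Psi-8\|_2+\|\Ric\|_2=O(\varepsilon^2)$. The outer annulus contributes $O(\varepsilon^6)$.

By \eqref{ric} and \eqref{annuli}, $\int|\Ric|^2|\Psi-2|\,\ud v=O(\varepsilon^6)$. Also $\int J(\Delta\Psi-8)\ud v=O(\varepsilon^5)$. So Lemma \ref{lem:curv} gives
$$\int_NQ\Psi\,\ud v=-8\int_NJ\,\ud v-2\int_N2|A|^2\ud v+o(\varepsilon^4)=\Big(\frac13-\frac14\Big)\pi^2\varepsilon^4+o(\varepsilon^4).$$
By \eqref{b}, $b=\varepsilon^4/128+o(\varepsilon^4)$, which is positive for small $\varepsilon$. \qed

\vspace{1em}
{\bf Proof of Theorem \ref{thm:main}:} Apply Section \ref{sec:neck} to the manifold just constructed. By Lemmas \ref{lem:norm}, \ref{lem:lower} and \ref{lem:upper}, we can fix $T$ so that $[g_T]$ is positive and $\inf\F_T<\inf_{\mathcal B}\F_T$, where $\mathcal B$ is the set of balanced functions. The manifold $M=M_T$ is simply connected by van Kampen's theorem.

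We work in $H^2(M)/\mr$. The complement of $\mathcal B$ is the disjoint union of the open sets $\mathcal O_\pm=\{V_\pm>V_\mp\}$. The reflection of $M$ exchanges these sets and preserves $\F_T$. So $\F=\F_T$ satisfies
\begin{equation}\label{gap}
\max\Big\{\inf_{\mathcal O_-}\F,\ \inf_{\mathcal O_+}\F\Big\}<\inf_{\mathcal B}\F .
\end{equation}
When $P\geq0$ has only constants in its kernel, \eqref{adams} holds with $E(\varphi)$ in place of $\int(\Delta\varphi)^2$; see \cite{CY}. Since $k<16\pi^2$, it follows that $\F_T(\varphi)\geq c\|\varphi\|^2-C$ for all $\varphi$, with constants now depending on $T$.

Let $g$ be any metric $C^4$-close to $g_T$, with functional $\F$, and keep the sets $\mathcal B$ and $\mathcal O_\pm$ fixed. Then $|\F-\F_T|\leq o(1)(1+\|\varphi\|^2)$ as $g\to g_T$. So in a neighbourhood of $g_T$ the class $[g]$ is positive, $E$ and $\F$ are coercive, and \eqref{gap} holds.

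The sets $\mathcal O_\pm\cup\mathcal B$ are weakly closed, so $\F$ has a minimizer $\varphi_\pm$ on each. By \eqref{gap}, $\varphi_\pm\in\mathcal O_\pm$. Thus $\varphi_-$ and $\varphi_+$ are distinct critical points. For $g=g_T$ both are global minimizers.

In the inner product $E$, the gradient of $\F$ is the identity plus a compact map. Being coercive, $\F$ satisfies the Palais--Smale condition. Every path from $\varphi_-$ to $\varphi_+$ meets $\mathcal B$. The mountain pass theorem therefore gives a critical point $\varphi_0$ with $\F(\varphi_0)>\F(\varphi_\pm)$. All three critical points are smooth, and after scaling they define three distinct metrics with $Q\equiv6$.

Next we show that every metric in $[g]$ with $Q>0$ has $R>0$, by the continuity argument of \cite{GM2}. Chang, Gursky and Yang proved that a positive class contains a metric with $Q>0$ and $R>0$ (this is the case $\delta=2/3$ of the regularized equation solved in \cite{CGY}). Join it to the given metric by a segment of functions $\varphi$. By \eqref{law}, $Q>0$ along the segment. If $\min J=0$ for some metric on the segment, then $Q=-\Delta J-2|A|^2\leq0$ at a minimum point, which is impossible. So $J$ stays positive.

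Finally, regard $\F$ as a function on the metrics of $[g]$. Its differential is invariant under conformal diffeomorphisms, so each of them changes $\F$ by an additive constant. These constants define a continuous homomorphism from the conformal group to $\mr$. As $k<16\pi^2$, $(M,[g])$ is not the round sphere, and this group is compact \cite{LF}. Hence the homomorphism is trivial, and isometric metrics in $[g]$ have the same value of $\F$. So the metric given by $\varphi_0$ is not isometric to those given by $\varphi_\pm$. \qed

\section{Sharp lower bound for $\lambda_1$}\label{sec:sharp}

Let $g=e^{2u}|\ud x|^2$ be a smooth metric on $\ms^n$ in stereographic coordinates, with $n\geq4$ even. Put $\gamma_n=(n-1)!|\ms^n|/2$ and $\ud\nu=\gamma_n^{-1}Q\,\ud v_g$. Then $\nu$ has mass $2$ and $u$ is its logarithmic potential. Below, norms and inner products are Euclidean. We identify $a\wedge a'$ with the matrix $a\otimes a'-a'\otimes a$, and use $\langle K,K'\rangle=\frac12\sum K_{il}K'_{il}$. For $x\neq y$ put $z=x-y$, let $\mathcal R$ be the reflection in $z^\perp$ acting on vectors and bivectors, and set
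$$W(x,y)=\nabla u(x)+2z/|z|^2 .$$
Then $\int W(x,y)\,\ud\nu(y)=0$. Differentiating the potential twice and inserting the result in
$$\Ric=-(n-2)(\nabla^2u-\ud u\otimes\ud u)-\big(\Delta u+(n-2)|\nabla u|^2\big)|\ud x|^2$$
gives
\begin{equation}\label{ricci}
\Ric_x(X,X)=\frac{n-2}2\int|X\wedge W(x,y)|^2\ud\nu(y).
\end{equation}
In particular $Q\geq0$ implies $\Ric\geq0$, as Li, Wei and Xu \cite{LWX} proved for complete metrics with $R\geq0$; see also \cite{LX}. The next identity links \eqref{ricci} to the Green's function of $P$.

\begin{lemma}\label{lem:identity}
Let $f\in C^\infty(\ms^n)$, $j=e^{(n-2)u}\nabla f$ and $\Xi(x,y)=j(x)\wedge W(x,y)$. Then
$$\iint\log\frac1{|z|}\,\dv j(x)\,\dv j(y)\,\ud x\ud y=\frac{n-2}{2(n-1)}\iint\langle\Xi(x,y),\mathcal R\,\Xi(y,x)\rangle\,\ud x\ud y .$$
\end{lemma}
\begin{proof}
We have $j=O(|x|^{2-2n})$, and all the kernels below are locally integrable, so we may integrate by parts. The left side equals $I_1-2I_2$, where
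$$I_1=\iint\frac{j(x)\cdot j(y)}{|z|^2},\qquad I_2=\iint\frac{(j(x)\cdot z)(j(y)\cdot z)}{|z|^4}.$$
Let $\Omega=j\wedge\nabla u$. Since $\partial_ij_l-\partial_lj_i=-(n-2)\Omega_{il}$, skew matrix fields $K$ satisfy
$$(n-2)\int\langle\Omega,K\rangle\,\ud x=\int j_l\,\partial_iK_{il}\,\ud x .$$
For a constant vector $a$ and a constant bivector $\Theta$,
$$\partial_i\frac{(a\wedge z)_{il}}{|z|^2}=-\frac{(n-3)a_l}{|z|^2}-\frac{2(a\cdot z)z_l}{|z|^4},\qquad\partial_i(\mathcal R\Theta)_{il}=-2(n-2)\frac{z_i\Theta_{il}}{|z|^2}.$$
Take $a=j(y)$ and $\Theta=\Omega(y)$, and exchange $x$ and $y$ in the second case. This gives
$$I_3:=\iint\frac{\langle\Omega(x),j(y)\wedge z\rangle}{|z|^2}=-\frac{(n-3)I_1+2I_2}{n-2},\qquad\iint\langle\Omega(x),\mathcal R\Omega(y)\rangle=-2I_3 .$$
Now $\Xi(x,y)=\Omega(x)+2j(x)\wedge z/|z|^2$ and $\mathcal R\,\Xi(y,x)=\mathcal R\Omega(y)+2j(y)\wedge z/|z|^2$. So the double integral on the right side of the lemma is
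$$-2I_3+4I_3+4(I_1-I_2)=\frac{2(n-1)}{n-2}(I_1-2I_2).\qedhere$$
\end{proof}

{\bf Proof of Theorem \ref{thm:eigen}:} (1) Let $P\varphi=\lambda_1\varphi$ with $\varphi\not\equiv0$. As in the proof of Andrews' inequality (see \cite{GS}), solve $\Delta_gf=\varphi$ and put $X=\nabla_gf$. Bochner's formula gives
$$\int\Ric(X,X)\,\ud v_g\leq\frac{n-1}n\int\varphi^2\ud v_g .$$
In Lemma \ref{lem:identity} we have $j=e^{nu}X$ and $\dv j=\varphi e^{nu}$. By the eigenvalue equation, the left side of the lemma is $\gamma_n\lambda_1^{-1}\int\varphi^2\ud v_g$. We use in turn the Cauchy--Schwarz inequality, the hypothesis $Q\geq(n-1)!$ with \eqref{ricci}, and Bochner's inequality:
\begin{align*}
\frac{\gamma_n}{\lambda_1}\int\varphi^2\ud v_g&\leq\frac{n-2}{2(n-1)}\iint|X(x)\wedge W(x,y)|^2\,\ud v_g(x)\ud v_g(y)\\
&\leq\frac{\gamma_n}{(n-1)\,(n-1)!}\int\Ric(X,X)\,\ud v_g\leq\frac{\gamma_n}{n!}\int\varphi^2\ud v_g .
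\end{align*}
Thus $\lambda_1\geq n!$.

Suppose that equality holds and that $Q>(n-1)!$ on a non-empty open set. Then $X(x)\wedge W(x,y)=0$ for all $x$ and all $y\neq x$ in that set. The map $y\mapsto W(x,y)$ is open, so $X\equiv0$, a contradiction. Hence $Q\equiv(n-1)!$, and $g$ is round of radius one by \cite{CY2,WX}. Conversely, the unit sphere has $\lambda_1=n!$.

(2) Take as background the mountain pass metric $g$, which has $Q\equiv6$ and is not a minimizer. If $\lambda_1(g)<24$ we are done, so assume $\lambda_1(g)\geq24$. For $\tau<1$ consider
$$\mathcal G(\varphi)=\frac12E(\varphi)+6\tau\int\varphi\,\ud v_g-\frac{\tau k}4\log\int e^{4\varphi}\ud v_g$$
on $H^2(M)/\mr$. Then $0$ is a non-degenerate local minimum of $\mathcal G$. For $\tau$ close to $1$ it is not a global minimum.

The functional $\mathcal G$ is coercive and satisfies the Palais--Smale condition. If all its critical points were non-degenerate local minima, their basins under the gradient flow would split $H^2(M)/\mr$ into at least two disjoint open sets. So there is a critical point $\varphi$ at which the Hessian is not positive definite. Normalize $\hat g=e^{2\varphi}g$ to have the same volume as $g$. On functions $\phi$ of $\hat g$-mean zero, the Hessian is $E(\phi)-24\tau\int\phi^2\ud v_{\hat g}$. Hence
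$$\lambda_1(\hat g)\leq24\tau,\qquad Q_{\hat g}=6\tau+6(1-\tau)e^{-4\varphi}>6\tau .$$
After scaling $\hat g$ so that $\min Q=6$, we have $\lambda_1<24$. Its scalar curvature is positive by the proof of Theorem \ref{thm:main}. \qed

\vspace{1em}
Our examples have $k$ close to $16\pi^2/3$, and the construction uses the topology of $N$. We do not know what happens for larger total Q-curvature.

\begin{question}
Is the metric with $Q\equiv6$ unique in every positive conformal class with $8\pi^2<k<16\pi^2$?
\end{question}

\end{document}
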